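\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newenvironment{paragr}[1][]{\par\medskip\noindent\refstepcounter{subsubsection}\textbf{\thesubsubsection. #1} }{\par}
\newtheorem{theorem}{Theorem}[subsubsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\A}{\mathbb A}
\newcommand{\RR}{\mathbb R}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bP}{\mathbf P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bs}{\backslash}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Eis}{\mathrm{Eis}}
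\newcommand{\Cl}{\mathrm{Cl}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Res}{Res}

\title{Waldspurger's formula for $\GL_{2n}$: the Guo--Jacquet and Prasad--Takloo-Bighash conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E/F$ be a quadratic extension of number fields and $A$ a central simple $F$-algebra of degree $2n$ containing $E$. We determine which cuspidal representations of $A^\times$, with cuspidal transfer to $\GL_{2n}$, have a non-zero period along the centralizer of $E$ against a given Hecke character. We also prove an Ichino--Ikeda type formula for this period. No local hypothesis is made. We identify the local factors of the formula by establishing an explicit Plancherel formula, and we prove the conjecture of Prasad and Takloo-Bighash for discrete series and arbitrary characters. The converse part of the Guo--Jacquet conjecture turns out to hold exactly under an explicit local condition, which can fail for every odd $n\geq 3$.
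\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The Guo--Jacquet periods}

\begin{paragr}
Waldspurger's theorem on toric periods \cite{Wa} has two classical extensions to higher rank. The first is the Gan--Gross--Prasad conjecture. For $U_n\times U_{n+1}$, its non-vanishing criterion and its refinement into an exact formula were completed by Beuzart-Plessis, Chaudouard and Zydor \cite{BPCZ}. The second extension, proposed by Guo and Jacquet \cite{Guo}, concerns the inner forms of $\GL_{2n}$. We prove the corresponding criterion and the corresponding formula.
\end{paragr}

\begin{paragr}\label{S:setting}
Let $E/F$ be a quadratic extension of number fields and $\A$ the ad\`ele ring of $F$. Let $A$ be a central simple $F$-algebra of degree $2n$ containing $E$, with reduced norm $\nu$, and let $B$ be the centralizer of $E$ in $A$. Set $G=A^\times$ and $H=B^\times$, and let $Z$ be the center of $G$. Fix a unitary character $\chi$ of $E^\times\bs\A_E^\times$, with restriction $\omega$ to $\A^\times$. We view $\chi$ as a character of $H(\A)$ through the reduced norm of $B$ over $E$.

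Let $\pi$ be a cuspidal automorphic representation of $G(\A)$ with central character $\omega^n$. Throughout the introduction we assume that its Jacquet--Langlands transfer $\Pi$ to $\GL_{2n}(\A)$ is cuspidal. The period is
$$\cP(\varphi)=\int_{Z(\A)H(F)\bs H(\A)}\varphi(h)\chi(h)^{-1}\,dh,\qquad \varphi\in\pi .$$
\end{paragr}

\begin{paragr}[Local signs.]\label{S:signs}
Consider the same data over a local field, where $E$ may now be split. Write $A=\Mat_r(D)$ with $D$ a division algebra. A Langlands parameter $\phi$ is called \emph{symplectic} (resp. \emph{orthogonal}) if it preserves a non-degenerate alternating (resp. symmetric) form up to the character $\omega$. For such a parameter put
$$\epsilon(\phi,\chi)=\epsilon(\tfrac12,\phi_E\otimes\chi^{-1},\psi_E),$$
where $\psi_E$ is a non-trivial character of $E$ which is trivial on $F$. This is a sign, and it equals $1$ when $E$ is split. We call the parameter of a representation of $G$ \emph{adapted} to $(A,\chi)$ if each of its irreducible symplectic summands $\phi'$ satisfies
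$$\epsilon(\phi',\chi)=(-1)^{\dim\phi'/\deg D}.$$
Unramified parameters are adapted, since they have no such summand.
\end{paragr}

\begin{paragr}[The non-vanishing criterion.]
Let $\phi_v$ be the parameter of $\Pi_v$ and $\Pi_E$ the base change of $\Pi$.

\begin{theorem}\label{thm:A}
The period $\cP$ is non-zero on $\pi$ if and only if the following three conditions hold:
\begin{enumerate}
\item the partial $L$-function $L^S(s,\Pi,\wedge^2\otimes\omega^{-1})$ has a pole at $s=1$;
\item $L(\frac12,\Pi_E\otimes\chi^{-1})\neq0$;
\item for every place $v$, the parameter $\phi_v$ is adapted to $(A_v,\chi_v)$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $\chi=1$, cases of this statement were obtained with a relative trace formula under local hypotheses \cite{FMW}, and by the residue method \cite{PWZ}. Xue and Zhang \cite{XZ} extended the conjecture to all $A$ and $\chi$, and proved cases of it under local hypotheses. The closest earlier work is that of Matringe, Offen and Yang \cite{MOY}. For $\chi=1$ they give a criterion in terms of $L$-functions, local distinction and a further local obstruction, and they deduce the direct implication of the Guo--Jacquet conjecture. Our global method is theirs; see Section \ref{ss:method}. We do not treat representations whose transfer is not cuspidal.
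\end{remark}

For $\chi=1$ and $n$ odd, the converse part of the Guo--Jacquet conjecture (see \cite{FMW}) predicts that conditions 1 and 2 produce a non-zero period on $\GL_n(D)$ for some quaternion algebra $D$. The precise answer is as follows.

\begin{corollary}\label{cor:GJ}
Let $\chi=1$, let $n$ be odd, and let $\Pi$ be a cuspidal representation of $\GL_{2n}(\A)$ satisfying conditions 1 and 2.
\begin{enumerate}
\item There is a quaternion algebra $D\supset E$ such that $\Pi$ comes from a representation of $\GL_n(D)$ with non-zero period if and only if, at each place $v$, one of the following holds:
\begin{itemize}
\item[(i)] every irreducible symplectic summand of $\phi_v$ has sign $1$;
\item[(ii)] every irreducible summand $\phi'$ of $\phi_v$ has even dimension, and has sign $(-1)^{\dim\phi'/2}$ if it is symplectic.
\end{itemize}
The algebra $D$ is then unique.
\item For every $E/F$ and every odd $n\geq3$, there is such a $\Pi$ for which the period vanishes for all central simple algebras $A$.
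\end{enumerate}
\end{corollary}
\end{paragr}

\begin{paragr}[The exact formula.]\label{S:alpha}
In general the matrix coefficients of $\pi_v$ are not integrable over $Z(F_v)\bs H(F_v)$, even when $\pi_v$ is tempered. We regularize the integral in the manner of Tate. Choose $\Phi_v\in C_c^\infty(B_v)$ with $\Phi_v(0)=1$ and an invariant inner product on $\pi_v$, and set
$$\cZ_v(s,\varphi,\varphi')=\int_{H(F_v)}\Phi_v(h)\,(\pi_v(h)\varphi,\varphi')\,\chi_v(h)^{-1}|\nu(h)|^s\,dh .$$
We shall see that this converges for $\Re s\gg0$ and continues meromorphically, and that the limit
\begin{equation}\label{eq:alpha}
\alpha_{\pi_v}(\varphi,\varphi')=\lim_{s\to0}\gamma(2s,\wedge^2\phi_v\otimes\omega_v^{-1},\psi_v)\,\cZ_v(s,\varphi,\varphi')
\end{equation}
exists. The local measures are fixed in \S\ref{S:measures}. The period, and the Petersson product on $Z(\A)G(F)\bs G(\A)$, are formed with Tamagawa measures. A star denotes a leading Laurent coefficient. For a finite set of places $S$, put
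$$\Delta_G^S=\zeta_F^{S,*}(1)\zeta_F^S(2)\cdots\zeta_F^S(2n),\qquad \Delta_H^S=\zeta_E^{S,*}(1)\zeta_E^S(2)\cdots\zeta_E^S(n).$$

\begin{theorem}\label{thm:B}
Assume condition 1 of Theorem \ref{thm:A}. For every non-zero $\varphi=\otimes_v\varphi_v\in\pi$ and every large enough $S$,
$$\frac{|\cP(\varphi)|^2}{(\varphi,\varphi)_{\rm Pet}}=\frac n2\cdot\frac{\Delta_G^S}{(\Delta_H^S)^2}\cdot\frac{L^S(\frac12,\Pi_E\otimes\chi^{-1})\,L^{S,*}(1,\Pi,\wedge^2\otimes\omega^{-1})}{L^S(1,\Pi,\Sym^2\otimes\omega^{-1})}\prod_{v\in S}\frac{\alpha_{\pi_v}(\varphi_v,\varphi_v)}{(\varphi_v,\varphi_v)} .$$
\end{theorem}

Temperedness is not assumed. For $n=1$ this is Waldspurger's formula.
\end{paragr}

\subsection{The local results}

\begin{paragr}[The conjecture of Prasad and Takloo-Bighash.]
In this section $F$ is a local field of characteristic zero, and the notation is that of \S\ref{S:signs}.

\begin{theorem}\label{thm:C}
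Assume that $F$ is non-Archimedean. Let $\delta$ be a discrete series representation of $G=\GL_r(D)$ with parameter $\phi$. Then $\Hom_H(\delta,\chi)\neq0$ if and only if $\phi$ is symplectic and $\epsilon(\phi,\chi)=(-1)^r$.
\end{theorem}

\begin{remark}
This was conjectured in \cite{PTB}. For $\chi=1$ see the work of Xue \cite{Xue}, S\'echerre \cite{Se} and Suzuki--Xue \cite{SX}. For non-trivial $\chi$, cases of Steinberg and of depth zero representations are treated in \cite{Ch} and \cite{CM}.
\end{remark}
\end{paragr}

\begin{paragr}[The Plancherel formula.]\label{S:Planch}
Let $\mathcal T$ be the set of tempered representations of $G$ with symplectic parameter. Near a point in general position, $\mathcal T$ is parametrized by $y\in\RR^l$ through
$$\phi=\bigoplus_{a=1}^k\phi_a\ \oplus\ \bigoplus_{b=1}^l\big(\phi'_b|\cdot|^{iy_b}\oplus\phi_b'^{\vee}\omega|\cdot|^{-iy_b}\big).$$
Here all summands are irreducible, and the $\phi_a$ are symplectic and distinct. We give $\mathcal T$ the measure whose density in these coordinates is
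$$d\mu_{\mathcal T}=2^{-k}\,|\gamma^*(0,\Sym^2\phi\otimes\omega^{-1},\psi)|\prod_b\frac{dy_b}{2\pi}.$$
For $\omega=1$ this is the expression of Hiraga--Ichino--Ikeda \cite{HII} for the Plancherel measure of $\mathrm{SO}_{2n+1}$. Let $\varepsilon(\pi)$ be the sign $\epsilon(\frac12,\wedge^2\phi\otimes\omega^{-1},\psi)$. Let $\mu_G$ be the Plancherel measure of $G$ for the central character $\omega^n$.

\begin{theorem}\label{thm:D}
Let $f(g)=\int\tr(\pi(g)T_\pi)\,d\mu_G(\pi)$ be a wave packet, where $\pi\mapsto T_\pi$ is smooth, compactly supported and finite under a maximal compact subgroup. Then
$$\int_{Z\bs H}f(h)\chi(h)^{-1}dh=\int_{\mathcal T}\varepsilon(\pi)\sum_\varphi\alpha_\pi(T_\pi\varphi,\varphi)\,d\mu_{\mathcal T}(\pi),$$
where $\varphi$ runs over an orthonormal basis of $\pi$. For $\pi\in\mathcal T$, the form $\varepsilon(\pi)\alpha_\pi$ is independent of $\Phi$, positive semi-definite, and $(H,\chi)$-equivariant in each variable.
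\end{theorem}

This is the spectral decomposition of $L^2(H\bs G,\chi)$. It shows that, up to the sign $\varepsilon(\pi_v)$, the tempered local factors in Theorem \ref{thm:B} are those prescribed by the conjecture of Sakellaridis and Venkatesh \cite{SV}. For $\GL_n\times\GL_n\subset\GL_{2n}$ over a $p$-adic field and $\chi=1$, a formula of this kind is due to Duhamel \cite{Du}.
\end{paragr}

\subsection{The method}\label{ss:method}

\begin{paragr}
Consider the Eisenstein series on $\GL_2(A)$ induced from $\pi$ and its twisted contragredient. We integrate its truncation over the centralizer of $E$. The open orbit on the flag variety contributes an intertwining period $J(s)$ in the sense of \cite{JLR}, and this is an Euler product. The closed orbit contributes the square of $\cP$. Their poles at $s=0$ must cancel. The idea of reading the period off this Maass--Selberg relation is due to Matringe, Offen and Yang \cite{MOY}.
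\end{paragr}

\begin{paragr}
It remains to understand the local factors of $J(s)$ for arbitrary $\chi$. We prove an exact local functional equation. For a discrete series it determines the parity of the order of vanishing, hence the order itself. Functional equations of local intertwining periods were used to study distinction in \cite{FLO}, \cite{Ma} and, for the present pairs with $\chi=1$, in \cite{SX}.

The parity involves a sign which does not depend on $E$. We compute it by taking $E$ split and applying a theorem of Beuzart-Plessis and Wan on Shalika models \cite{BPW}. Theorem \ref{thm:D} then follows from a spectral limit of the type introduced by Beuzart-Plessis in \cite{BP}.
\end{paragr}

\subsection{Outline of the paper}

Chapter \ref{ch:prelim} fixes notation and collects facts on intertwining operators and discrete series. Chapter \ref{ch:local} introduces the local intertwining periods. Chapter \ref{ch:global} contains the global arguments, including the proof of the local functional equation. In Chapter \ref{ch:order} we find the order of the local factors and prove Theorem \ref{thm:C}. Theorem \ref{thm:D} is proved in Chapter \ref{ch:Planch}, and the global statements in Chapter \ref{ch:end}.

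\section{Preliminaries}\label{ch:prelim}

\subsection{General notation}

\begin{paragr}
From now on $F$ is a number field or a local field of characteristic zero, and $A=\Mat_r(D)$ has arbitrary degree $m$. We let $E=F[\tau]$, with $\tau^2=d\in F^\times$, be a quadratic \'etale algebra, not necessarily contained in $A$. The characters $\chi$ and $\omega$ are unitary.

The notation $E\subset A$ includes the condition that $A$ is free over $E$. In that case $m=2n$, the groups $B$ and $H$ are defined, and $A=B\oplus jB$ for some $j\in A^\times$ with $j\tau=-\tau j$.

We fix a non-trivial additive character $\psi$ and set $\psi_E(z)=\psi(\tr_{E/F}(\tau z)/2)$. Local factors are taken with respect to $\psi$ or $\psi_E$.
\end{paragr}

\begin{paragr}[Measures.]\label{S:measures}
Locally, $F$, $A$ and $B$ carry the measures which are self-dual for $\psi$ composed with the reduced trace to $F$. We equip $Z$, $G$ and $H$ with $dz/|z|$, $dx/|\nu(x)|^m$ and $db/|\nu(b)|^n$, and similarly for other unit groups.

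Globally we use Tamagawa measures, normalized as in \cite{BPCZ}. For $S$ large, the measure on $G(\A)$ is the product of the local measures at $S$ and of the measure giving volume $1/\Delta_G^S$ to the integral points outside $S$. The measure on $F^\times\bs\A^\times$ pushes forward under $\log|\cdot|$ to Lebesgue measure.
\end{paragr}

\begin{paragr}[Representations.]\label{S:reps}
Let $F$ be local. Representations are smooth and of finite length, and of Casselman--Wallach type if $F$ is Archimedean. Discrete series are unitary. We write $\pi_1\times\pi_2$ for normalized induction, $\omega_\pi$ for the central character, and
$$\pi_s=\pi\otimes|\nu|^s,\qquad \pi^*=\pi^\vee\otimes(\omega\circ\nu).$$
The parameter of $\pi_1\times\pi_2$ is by definition the sum of the two parameters. We set
$$\Lambda\phi=\wedge^2\phi\otimes\omega^{-1},\qquad \Sigma\phi=\Sym^2\phi\otimes\omega^{-1}.$$
By a \emph{cuspidal} representation we mean a supercuspidal one if $F$ is non-Archimedean, and an irreducible representation of $D^\times$ otherwise. Every irreducible representation embeds in a product of cuspidal ones.

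The $\gamma$-factors of tensor products, of $\Lambda\phi$, of $\Sigma\phi$ and of $\phi_E\otimes\chi^{-1}$ do not change on passing to a subquotient. They agree with the Langlands--Shahidi factors \cite{Sh1}, \cite{She}, so they occur in the global functional equations. If $\phi$ is tempered, the zeros of $\gamma(s,\phi)$ lie in $\Re s\leq0$ and its poles in $\Re s\geq1$. Its order at $0$ is the multiplicity of the trivial representation in $\phi$.
\end{paragr}

\subsection{Intertwining operators}

\begin{paragr}
Let $\pi_i$ be representations of groups $\GL_{r_i}(D)$ of degrees $m_i$, with parameters $\phi_i$. Let $M:\pi_1\times\pi_2\to\pi_2\times\pi_1$ be the standard intertwining operator, formed with the block permutation matrix and the self-dual measure. Set
$$N(\pi_1,\pi_2)=\omega_{\pi_2}(-1)^{m_1}\gamma(0,\phi_1\otimes\phi_2^\vee)\,M .$$
This is meromorphic under twisting. By the formula for the Plancherel measure (\cite{Sh1}, and \cite[Ch.~2]{AC} for inner forms), these operators are multiplicative in $\pi_1$ and $\pi_2$, satisfy the braid relations, and satisfy $N(\pi_2,\pi_1)N(\pi_1,\pi_2)=1$.

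We call $\pi$ \emph{almost tempered} if $\pi=(\delta_1)_{e_1}\times\cdots\times(\delta_k)_{e_k}$ with $\delta_i$ in the discrete series and $-\frac12<e_i<\frac12$. The local components of the representations in \S\ref{S:setting} have this form \cite{JS}, \cite{BR}.

\begin{lemma}\label{lem:N}
\begin{enumerate}
\item If $\delta,\delta'$ are discrete series, then $N(\delta_z,\delta')$ is holomorphic and invertible for $|\Re z|<1$.
\item If $\pi$ is almost tempered, then $N(\pi_s,\pi_{-s})$ is the identity at $s=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. The operator is unitary on the imaginary axis. For $0<\Re z<1$ it is holomorphic and non-zero, and $\delta_z\times\delta'$ is irreducible \cite{Ta}, \cite{BR}. The remaining range follows by taking inverses.

2. First let $\pi=\delta$ be a discrete series. Write $\bar n(y)=\left(\begin{smallmatrix}1&0\\y&1\end{smallmatrix}\right)$. Up to the exchange of the two tensor factors,
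$$Mf(1)=\int_G(\delta(-y)\otimes\delta(y^{-1}))f(\bar n(y))\,|\nu(y)|^{2s}dy .$$
By Schur orthogonality, the residue of $M$ at $0$ is a positive multiple of $\omega_\delta(-1)$. Hence $N(\delta,\delta)$ is a sign which depends only on the parameter of $\delta$. For split $A$ this sign is $1$ by \cite{KS}, so it is always $1$.

In general, by 1, the operator is attached to a permutation which fixes the sequence of inducing data. Such a permutation is a product of transpositions of equal entries. Each of the corresponding operators is conjugate to one of the type just treated.
\end{proof}
\end{paragr}

\subsection{Discrete series of the symmetric space}

\begin{paragr}
Let $F$ be local and $E\subset A$. Let $\Xi$ be the Harish-Chandra function of $G$ and $\sigma$ a logarithmic norm on $Z\bs G$. For $N$ large,
\begin{equation}\label{eq:Xi}
\int_{Z\bs H}\Xi(h)\sigma(h)^{-N}dh<\infty .
\end{equation}
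By the Cartan decomposition of $H$, it suffices to check that, for each cocharacter of $H$, the sum of the absolute values of its weights on $jB$ is at least that on $B$. Over $\bar F$ this is the elementary inequality
$$2\sum_{i,k}|a_i-b_k|\geq\sum_{i,k}|a_i-a_k|+\sum_{i,k}|b_i-b_k|,\qquad a,b\in\RR^n.$$

We call a discrete series $\delta$ of $G$ \emph{distinguished} if $\omega_\delta=\omega^n$ and $\int_{Z\bs H}c(h)\chi(h)^{-1}dh\neq0$ for some matrix coefficient $c$ of $\delta$.

\begin{lemma}\label{lem:dist}
Let $F$ be non-Archimedean.
\begin{enumerate}
\item The following are equivalent: $\delta$ is distinguished; $\delta$ embeds in $L^2(H\bs G,\chi)$; $\Hom_H(\delta,\chi)\neq0$.
\item If $E$ is split, this property depends only on $\omega$ and on the parameter of $\delta$. It does not depend otherwise on $\chi$, or on the algebra $A\supset E$.
\end{enumerate}
\end{lemma}

\begin{proof}
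1. Set $f^H(g)=\int_{Z\bs H}f(hg)\chi(h)^{-1}dh$ and $\tilde f(g)=\overline{f(g^{-1})}$. Then $\|f^H\|^2=(f*\tilde f)^H(1)$. So by \eqref{eq:Xi}, the map $f\mapsto f^H$ is continuous from the Harish-Chandra Schwartz space to $L^2(H\bs G,\chi)$, and it has dense image. The $\delta$-isotypic part of the target therefore comes from the matrix coefficients of $\delta$. This gives the first equivalence, and both conditions clearly imply the third.

Conversely let $\ell\in\Hom_H(\delta,\chi)$. We argue as in \cite{KT}. By \cite{BO}, $G$ is a finite union of sets $HT^+\Omega$. Here $\Omega$ is compact, and $T^+$ is the chamber of a split torus contracting a parabolic subgroup $Q$ for which $HQ$ is open. For a small compact open subgroup $K'$ we have $K'=(K'\cap H)(K'\cap Q)$, and $\chi$ is trivial on $K'\cap H$. Hence $\ell(\delta(t)\varphi)$ coincides on $T^+$ with an ordinary matrix coefficient. It is thus $O(\delta_Q(t)^{1/2}\sigma(t)^{-N})$ for all $N$. The volume of $H\bs Ht\Omega$ is $O(\delta_Q(t)^{-1})$. So $g\mapsto\ell(\delta(g)\varphi)$ is square-integrable.

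2. Here $A=\Mat_2(A')$ and $H=A'^\times\times A'^\times$ is the Levi factor of a parabolic subgroup with unipotent radical $A'$. Fourier transform on $A'$ identifies $L^2(H\bs G,\chi)$ with the representation unitarily induced from the character $\omega\otimes\psi$ of the Shalika subgroup. By \cite{BPW}, a discrete series embeds in the latter if and only if it has an $\omega$-Shalika functional, and this condition is invariant under the Jacquet--Langlands correspondence.
\end{proof}
\end{paragr}

\begin{paragr}
Let $b\mapsto c_b$ be a smooth compactly supported map from $B$ to the Harish-Chandra Schwartz functions on $G$ with a given unitary central character. If that character is $\omega^n$, then
\begin{equation}\label{eq:Tate}
\lim_{s\to0^+}2ns\,\gamma^*(0,\mathbf 1)\int_Hc_h(h)\chi(h)^{-1}|\nu(h)|^sdh=\int_{Z\bs H}c_0(h)\chi(h)^{-1}dh .
\end{equation}
Otherwise the limit is $0$. To see this, integrate first over $Z$, which gives a Tate integral, and then apply dominated convergence using \eqref{eq:Xi}.
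\end{paragr}

\section{Local intertwining periods}\label{ch:local}

In this chapter we define the local functionals and reduce their study to cuspidal representations. We also relate them to the integrals of \S\ref{S:alpha}.

\subsection{Definitions}

\begin{paragr}[Orbits.]\label{S:orbits}
Let $\bG=\GL_2(A)$ and let $\bP$ be its upper triangular parabolic subgroup. Embed $E$ in $\Mat_2(A)$ by $\tau\mapsto\left(\begin{smallmatrix}0&1\\d&0\end{smallmatrix}\right)$. The centralizer of $E$ in $\bG$ is
$$\bH=\left\{\begin{pmatrix}a&b\\db&a\end{pmatrix}\right\}\simeq(A\otimes E)^\times .$$
We view $\chi$ as a character of $\bH$ through the reduced norm $\nu_E$ over $E$. The group $\bP\cap\bH$ is the diagonal copy of $G$, and on it $\chi=\omega\circ\nu$.

Identify $\bP\bs\bG$ with the set of $r$-dimensional $D$-subspaces $W$ of $V=D^{2r}$. Put $W_0=W\cap\tau W$. Since $D\otimes E$ is semisimple, the $\bH$-orbit of $W$ is determined by the isomorphism class of the module $W_0$. There are three kinds of orbits.
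\begin{itemize}
\item If $W_0=0$ we get the open orbit $G\bs\bH$.
\item If $0\neq W_0\neq W$, the stabilizer of $W$ contains the unipotent group $\Hom_E(V/W_0,W_0)$. This group acts trivially on $V/W$ and maps onto the unipotent radical $\Hom(W/W_0,W_0)$ in $\GL(W)$.
\item If $W_0=W$ the orbit is closed. We call it \emph{balanced} if $W$ is free over $E$.
\end{itemize}
A balanced orbit exists exactly when $E\subset A$. It is then unique, and we denote it by $Y$.
\end{paragr}

\begin{paragr}\label{S:J}
Let $F$ be local. Set $I(\pi)=\pi\times\pi^*$, and let $\langle\cdot\rangle$ be the natural contraction on $\pi\otimes\pi^*$. For $f\in I(\pi)$ put
$$J_\pi(f)=\int_{G\bs\bH}\langle f(h)\rangle\,\chi(h)^{-1}dh,\qquad J^\natural_\pi=\gamma(0,\Lambda\phi)\,J_\pi .$$
We always regard these as the members at $s=0$ of the families attached to $\pi_s$. On sections supported in the open orbit, $J_{\pi_s}$ is entire and can be made non-zero at any given point. So the family of functionals $J_{\pi_s}$ has no zeros.

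We say that $\pi$ \emph{satisfies} (FE) if $J_{\pi_s}$ extends to a meromorphic family of continuous functionals and, identically in the twist,
\begin{equation}\label{eq:FE}
J^\natural_{\pi^*}\circ N(\pi,\pi^*)=\kappa_A\,\gamma(\tfrac12,\phi_E\otimes\chi^{-1})\,J^\natural_\pi,\qquad \kappa_A=(-1)^{m-r}\omega(-1)^{m(m+1)/2}.
\end{equation}
\end{paragr}

\subsection{Characters of division algebras}

\begin{paragr}
\begin{proposition}\label{prop:char}
Let $A=D$ and $\pi=\mu\circ\nu$. Then $\pi$ satisfies (FE). If $\mu$ is unitary, $J_{\pi_s}$ converges absolutely for $\Re s>0$. If moreover $E$ is split or $m=1$, it converges for $\Re s>-\frac12$.
\end{proposition}

\begin{proof}
Absorb $s$ into $\mu$ and put $\xi=\mu^2\omega^{-1}$, $\theta=(\mu\circ N_{E/F})\chi^{-1}$. Every section of $I(\pi)$ has the form
$$f(g)=(\mu|\cdot|^{m/2})(\nu(g))\int_G\Psi((0,t)g)\,(\xi|\cdot|^m)(\nu(t))\,dt$$
with $\Psi$ a Schwartz function on $A^2$. Then
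$$J_\pi(f)=\int_{\bH}\Psi((0,1)h)\,(\theta|\cdot|_E^{m/2})(\nu_E(h))\,dh .$$
This is a Godement--Jacquet integral for $A\otimes E$ \cite{GJ}, which gives the convergence and the continuation.

Put $\widehat\Psi\binom uv=\iint\Psi(x,y)\psi(\tr(xu+yv))\,dx\,dy$. We have
$$Mf(1)=\mu(-1)^m\int_G\int_A\Psi(t,y)\,dy\ \xi(\nu(t))\,dt.$$
Apply the Godement--Jacquet functional equation for $A$ to this expression and to its translates. With $c=(-1)^{m-1}\prod_{i=0}^{m-1}\gamma(-i,\xi)$ we find
$$Mf(g)=c^{-1}\mu(-1)^m(\mu|\cdot|^{-m/2})(\nu(g))\int_G\widehat\Psi\big(g^{-1}\tbinom t0\big)(\xi^{-1}|\cdot|^m)(\nu(t))\,dt .$$
Hence
$$J_{\pi^*}(Mf)=c^{-1}\mu(-1)^m\int_{\bH}\widehat\Psi\big(h\tbinom10\big)(\theta^{-1}|\cdot|_E^{m/2})(\nu_E(h))\,dh .$$
The Fourier pairing of $(0,1)h$ with $h'\binom10$ is $\psi_E(\tr hh')$. The sign in the functional equation for $A\otimes E$ is $1$. Therefore
$$J_{\pi^*}(Mf)=c^{-1}\mu(-1)^m\gamma(\tfrac12,\phi_E\otimes\chi^{-1})\,J_\pi(f).$$
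The $\gamma$-factors attached to $\phi$ are those of $\bigoplus_{i=1}^m\mu|\cdot|^{(m+1)/2-i}$. This gives
$$\frac{\gamma(0,\Sigma\phi)}{\gamma(1,\Lambda\phi)}=\prod_{i=0}^{m-1}\gamma(-i,\xi),\qquad \gamma(0,(\Lambda\phi)^\vee)\,\gamma(1,\Lambda\phi)=\omega(-1)^{m(m-1)/2}.$$
Since $N(\pi,\pi^*)=(\mu\omega)(-1)^m\gamma(0,\Lambda\phi)\gamma(0,\Sigma\phi)M$, we obtain \eqref{eq:FE}.
\end{proof}
\end{paragr}

\subsection{Parabolic induction}

\begin{paragr}
Let $\pi=\pi_1\times\pi_2$ be induced from a parabolic subgroup $Q$ of $G$ with Levi factor $G_1\times G_2$. Let $Q_E\subset\bH$ be its base change. Let $w$ be the permutation matrix exchanging the second and third of the four blocks of $\bG$. Then $wQ_Ew^{-1}$ is the intersection of $w\bH w^{-1}$ with the standard parabolic subgroup of Levi factor $\bG_1\times\bG_2$. Its modulus character is the square root of the modulus character of that parabolic subgroup.

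So an $(\bH_1\times\bH_2,\chi)$-equivariant functional $\ell$ on $I(\pi_1)\boxtimes I(\pi_2)$ gives a functional on $I(\pi_1)\times I(\pi_2)$:
$$\Cl(\ell)(f)=\int_{Q_E\bs\bH}\ell(f(wh))\chi(h)^{-1}dh .$$
The domain of integration is a compact orbit. Hence $\Cl$ is injective and preserves holomorphy.

\begin{proposition}\label{prop:mult}
There is a constant $c>0$, independent of the representations, such that
\begin{equation}\label{eq:mult}
J_\pi=c\,\Cl(J_{\pi_1}\otimes J_{\pi_2})\circ M,\qquad J^\natural_\pi=c\,\omega_{\pi_1^*}(-1)^{m_2}\,\Cl(J^\natural_{\pi_1}\otimes J^\natural_{\pi_2})\circ N(\pi_2,\pi_1^*).
\end{equation}
Here $M$ and $N$ exchange the two middle factors of $I(\pi)=\pi_1\times\pi_2\times\pi_1^*\times\pi_2^*$. The first identity holds whenever the integrand is non-negative or absolutely integrable.
\end{proposition}

\begin{proof}
The contraction on $\pi\otimes\pi^*$ is an integral over $Q\bs G$. So $J_\pi$ is an integral over $Q\bs\bH$. We integrate first over the unipotent part of $Q\bs Q_E$, then over its Levi part $(G_1\bs\bH_1)\times(G_2\bs\bH_2)$, and then over $Q_E\bs\bH$.

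The unipotent part is represented by the matrices
$$\begin{pmatrix}1&x\\dx&1\end{pmatrix}=\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}1&0\\dx&1\end{pmatrix},$$
with $x$ in the nilradical of the Lie algebra of $Q$, so that $x^2=0$. Sections are left invariant under the first factor. The second factor runs over the opposite root group between the second and third blocks, so the first integration gives $M$. The other two integrations give $J_{\pi_1}\otimes J_{\pi_2}$ and $\Cl$.

The second identity follows from $\Lambda\phi=\Lambda\phi_1\oplus\Lambda\phi_2\oplus(\phi_1\otimes\phi_2\otimes\omega^{-1})$.
\end{proof}
\end{paragr}

\begin{paragr}
\begin{corollary}\label{cor:loc}
\begin{enumerate}
\item The integral $J_{\pi_s}$ converges absolutely for $\Re s\gg0$, and for $\Re s>0$ if $\pi$ is tempered.
\item Suppose that all data are unramified and that the integral points have volume $1$. If $f^0$ is spherical with $\langle f^0(1)\rangle=1$, then
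$$J_{\pi_s}(f^0)=\frac{L(s+\frac12,\phi_E\otimes\chi^{-1})\,L(2s,\Lambda\phi)}{L(2s+1,\Sigma\phi)} .$$
\item Property (FE) passes from $\pi_1$ and $\pi_2$ to $\pi_1\times\pi_2$, and from a representation to its subrepresentations.
\end{enumerate}
\end{corollary}

\begin{proof}
1. Matrix coefficients are bounded by spherical functions with real parameter, and by $\Xi$ in the tempered case. So we may assume that $\chi=1$, that $f\geq0$, and that $\pi$ is induced from positive characters of $D^\times$, trivial in the tempered case. Now apply Propositions \ref{prop:mult} and \ref{prop:char}.

2. For $m=1$ this follows from the proof of Proposition \ref{prop:char}. In general use \eqref{eq:mult} and the Gindikin--Karpelevich formula.

3. The operator $N(\pi,\pi^*)$ factors as
$$N(\pi_1,\pi_2^*)\circ\big(N(\pi_1,\pi_1^*)\times N(\pi_2,\pi_2^*)\big)\circ N(\pi_2,\pi_1^*).$$
Apply \eqref{eq:mult} to $\pi^*$. The operator $N(\pi_2^*,\pi_1)$ occurring there cancels $N(\pi_1,\pi_2^*)$. Then use \eqref{eq:FE} for $\pi_1$ and $\pi_2$. The two signs in \eqref{eq:mult} differ by $\omega(-1)^{m_1m_2}$, and $\kappa_A=\omega(-1)^{m_1m_2}\kappa_{A_1}\kappa_{A_2}$.

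If $\pi'\subset\pi$, then $\pi'\times\pi^*$ is a subrepresentation of $I(\pi)$ which surjects onto $I(\pi')$. These maps are compatible with $J$ and $M$, and the $\gamma$-factors of $\pi$ and $\pi'$ agree.
\end{proof}
\end{paragr}

\subsection{A formula near the balanced orbit}

\begin{paragr}
Assume $E\subset A$, and put
$$j'=2j\tau^{-1},\qquad g_0=\begin{pmatrix}j'&\tau^{-1}\\0&1\end{pmatrix}\bar n(j).$$
Conjugation by $g_0$ takes $\diag(\tau,\tau)$ to $\left(\begin{smallmatrix}0&1\\d&0\end{smallmatrix}\right)$, and $\GL_2(B)$ to $\bH$. Thus $Y=\bP g_0^{-1}\bH$. Let $R$ denote right translation.

\begin{lemma}\label{lem:near}
There is a constant $c>0$ such that, for $f\in I(\pi_s)$ and $\Re s\gg0$,
\begin{equation}\label{eq:near}
J_{\pi_s}(R(g_0)f)=c\,|\nu(j')|^s\int_B\int_H\big\langle(\pi(j'h)\otimes1)f(\bar n(y+jh))\big\rangle\,\chi(h)^{-1}|\nu(h)|^s\,dh\,dy .
\end{equation}
For global data, the product of the constants $c$ over all places is $1$.
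\end{lemma}

\begin{proof}
The left side is the integral of $\langle f(g_0x)\rangle\chi(x)^{-1}$ over $x\in g_0^{-1}Gg_0\bs\GL_2(B)$. A dense open subset of this space is parametrized by $x=\diag(h,1)\bar n(y)$, with $h\in H$ and $y\in B$, because
$$\bar n(j)\diag(h,1)\bar n(y)=\diag(h,1)\,\bar n(y+jh).$$
Right translation by $\diag(h_0,1)$ sends $(h,y)$ to $(hh_0,yh_0)$. So the invariant measure is a multiple of $|\nu(h)|^{-n}dh\,dy$. The factor $|\nu(h)|^{-n}$ cancels the square root of the modulus character of $\bP$. Both measures come from rational volume forms, so the last assertion is the product formula.
\end{proof}

Take $f$ supported in the big cell, with
\begin{equation}\label{eq:section}
f(\bar n(y+jb))=\Phi'(y)\Phi(b)\,\varphi\otimes\pi^*(j')\overline{\varphi'},\qquad \int_B\Phi'=1 .
\end{equation}
Here $\pi$ is unitary and $\overline{\varphi'}\in\pi^*$ is the linear form $(\cdot,\varphi')$. Then \eqref{eq:near} equals $c\,(\omega|\cdot|^s)(\nu(j'))\,\cZ(s,\varphi,\varphi')$.
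\end{paragr}

\section{Periods of truncated Eisenstein series}\label{ch:global}

This chapter establishes the Maass--Selberg relation, following \cite{JLR} and \cite{MOY}. We then draw two local consequences by globalization.

\subsection{The Maass--Selberg relation}

\begin{paragr}
Let $F$ be a number field and $\pi$ any unitary cuspidal representation of $G(\A)$, with transfer $\Pi$. Here $E$ may be split and $\Pi$ need not be cuspidal. Realize $\pi^*$ on the functions $\bar\varphi\cdot(\omega\circ\nu)$, with the contraction given by the Petersson product.

Let $\ell$ be the function on $\bG(\A)$ which extends $\diag(a,b)\mapsto\log|\nu(a)/\nu(b)|$ by the Iwasawa decomposition. For $f\in I(\pi)$ let $f_s=e^{s\ell}f$. We have the Eisenstein series $\Eis(f,s)$ and the intertwining operator $M(s):I(\pi)\to I(\pi^*)$. Both are meromorphic on smooth sections \cite{La}.

Let $J(f,s)$ be the ad\`elic version of the integral in \S\ref{S:J}. Let $S$ be large and let $f$ be spherical outside $S$. By Corollary \ref{cor:loc} and the functional equations of the $L$-functions,
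\begin{align}
J(f,s)&=\frac{\Delta_G^S}{\Delta_{\bH}^S}\,\frac{L^S(s+\frac12,\Pi_E\otimes\chi^{-1})\,L^S(1-2s,(\Lambda\Pi)^\vee)}{L^S(1+2s,\Sigma\Pi)}\prod_{v\in S}J^\natural_{\pi_{v,s}}(f_v),\label{eq:Euler}\\
M(s)&=\frac{L^S(1-2s,(\Lambda\Pi\oplus\Sigma\Pi)^\vee)}{L^S(1+2s,\Lambda\Pi\oplus\Sigma\Pi)}\bigotimes_{v\in S}N(\pi_{v,s},\pi^*_{v,-s}).\label{eq:M}
\end{align}

Suppose that $E\subset A$ is a field and $\omega_\pi=\omega^n$. Let $\mathbf Q=\bP\cap\GL_2(B)$, and define a functional $\cR$ on $I(\pi)$ by
\begin{equation}\label{eq:R}
\cR(R(g_0)f)=\int_{\mathbf Q(\A)\bs\GL_2(B\otimes\A)}(\cP\otimes\cP)(f(h))\,\chi(h)^{-1}dh .
\end{equation}

\begin{proposition}\label{prop:MS}
\begin{enumerate}
\item The family $J(\cdot,s)$ is meromorphic, and $J(M(s)f,-s)=J(f,s)$.
\item If $E\subset A$ is a field, $\omega_\pi=\omega^n$ and $\pi^*=\pi$, then
$$\Res_{s=0}J(f,s)=\tfrac1{2n}\big(\cR(M(0)f)-\cR(f)\big).$$
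\end{enumerate}
\end{proposition}

\begin{proof}
For $\Re s\gg0$ and $T\gg0$, Arthur's truncation \cite{Ar1} of $\Eis(f,s)$ is
$$g\mapsto\sum_{\gamma\in\bP(F)\bs\bG(F)}\big(f_s\,\mathbf 1_{\ell\leq T}-(M(s)f)_{-s}\,\mathbf 1_{\ell>T}\big)(\gamma g).$$
Cusp forms decay rapidly. So the sum of the absolute values decays on $Z(\A)\bG(F)\bs\bG(\A)$, to an order which tends to infinity with $\Re s$. We may therefore integrate against $\chi^{-1}$ over $Z(\A)\bH(F)\bs\bH(\A)$ orbit by orbit.

The orbits with $0\neq W_0\neq W$ contribute $0$, by \S\ref{S:orbits} and cuspidality.

On the open orbit $V=W\oplus\tau W$, and $\tau$ changes heights by a bounded factor. So the height of a translate of $W$ under $\bH(\A)$ is bounded below, relative to that of $V$. This means that $\ell$ is bounded above on $\bH(\A)$. For $T$ large the open orbit thus contributes exactly $J(f,s)$.

The stabilizer of a point of a closed orbit is a parabolic subgroup of $\bH$ containing the center $Z\times Z$ of the Levi factor of $\bP$. Integrating over $(Z\times Z)/Z$, we get terms of the form $e^{(c\pm s)T}$ times meromorphic functions of $s$. Under the hypotheses of 2, the only closed orbit is $Y$. There $c=0$, and since $\ell(\diag(z,1))=2n\log|z|$, the total is
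\begin{equation}\label{eq:MS}
J(f,s)+\frac{e^{sT}}{2ns}\,\cR(f)-\frac{e^{-sT}}{2ns}\,\cR(M(s)f).
\end{equation}

The truncated series is rapidly decreasing and meromorphic in $s$. This gives the continuation of $J$. Comparing the terms independent of $T$ in $\Eis(f,s)=\Eis(M(s)f,-s)$ gives the functional equation. Finally $\Eis(f,s)$ is holomorphic at $0$. Hence so is \eqref{eq:MS}, which proves 2.
\end{proof}
\end{paragr}

\subsection{The local functional equation}

\begin{paragr}
Let the data be local again. Changing $\psi$, or multiplying $d$ by a square, does not affect the zeros and poles of $J^\natural$. We may therefore assume that $\psi$ and $d$ come from a number field with at least two Archimedean places, with $d=1$ if $E$ is split.

\begin{theorem}\label{thm:FE}
Every irreducible representation satisfies (FE).
\end{theorem}

\begin{proof}
By Corollary \ref{cor:loc} it suffices to treat a unitary cuspidal representation $\rho$. Let $F$ now denote the number field and $v$ the given place. Extend the given character to a unitary Hecke character $\chi$ of $E$. Choose a division algebra $A$ with the given component at $v$, with invariant $1/m$ at some finite places $w_1,\dots,w_k$, and split elsewhere.

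Consider $f=\otimes f_w\in C_c^\infty(G(\A))$ with $f(1)\neq0$, chosen as follows. At $v$ take a matrix coefficient of $\rho$ times a function of $|\nu|$. At the other finite places take the characteristic function of the units of a maximal order. At another Archimedean place take a function of small support. Then $\sum_{\gamma\in G(F)}f(\gamma)=f(1)\neq0$. Decomposing this Poincar\'e series, we find a cuspidal $\pi$ such that $\pi_v$ is a twist $\rho_{it}$, each $\pi_{w_i}$ is a character, and every other $\pi_w$ embeds in a principal series.

By Proposition \ref{prop:char} and Corollary \ref{cor:loc}, $\pi_w$ satisfies (FE) for all $w\neq v$. Then \eqref{eq:Euler} and Proposition \ref{prop:MS} give the continuation at $v$. Insert \eqref{eq:Euler} and \eqref{eq:M} in the functional equation of $J$. The exterior and symmetric square factors cancel, and we obtain
$$\prod_{w\in S}J^\natural_{\pi^*_{w,-s}}(Nf_w)=\prod_{w\in S}\gamma(s+\tfrac12,\phi_{w,E}\otimes\chi_w^{-1})\,J^\natural_{\pi_{w,s}}(f_w).$$
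Since $\prod_w\kappa_{A_w}=1$, identity \eqref{eq:FE} holds at $v$.
\end{proof}
\end{paragr}

\subsection{Self-duality}

\begin{paragr}
\begin{lemma}\label{lem:sdglobal}
Let $F$ be a number field and $E\subset A$ a field. If $\cP$ is non-zero on a cuspidal representation $\pi$, then $\pi=\pi^*$.
\end{lemma}

\begin{proof}
By strong multiplicity one \cite{BR}, it suffices to work at a place where all data are unramified. There $\pi_v$ is a quotient of some $\mu_1\times\cdots\times\mu_m$, which therefore has a non-zero $(H,\chi)$-equivariant functional. We apply the geometric lemma \cite{Of}. After conjugation, $\tau$ is a monomial matrix, and $\mu\,\delta_{Q}^{1/2}=\chi\,\delta_{Q\cap H}$ on the diagonal matrices of $H$. Here $Q$ is the standard Borel subgroup.

The matrix $\tau$ induces an involution of $\{1,\dots,m\}$. Only the roots joining two fixed indices contribute to $\delta_{Q\cap H}\delta_Q^{-1/2}$. If $i$ and $k$ are exchanged, we get $\mu_i\mu_k=\omega$.

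Fixed indices occur only if $E_v$ is split. Write $\chi=(\chi_+,\chi_-)$. Each fixed index $i$ carries a sign $e_i$, and these signs sum to $0$. With $s_i$ the sum of the signs up to and including $i$, the condition reads
$$\mu_i=\chi_{e_i}|\cdot|^{-e_i(s_i-e_i/2)}.$$
The partial sums form a closed path in $\mathbb Z$. Its upward and downward steps can be matched at equal heights $s_i-e_i/2$. For matched indices we again have $\mu_i\mu_k=\omega$. Thus $\pi_v\simeq\pi_v^*$.
\end{proof}

\begin{corollary}\label{cor:sdcusp}
Over a non-Archimedean field, a distinguished supercuspidal representation $\rho$ satisfies $\rho\simeq\rho^*$.
\end{corollary}

\begin{proof}
We use the argument of \cite{PSP}. Globalize $E\subset A$, with $E$ a field and $A$ a division algebra. If $E_v$ is a field, extend $\chi_v$ to a Hecke character. If $E_v$ is split, we need only prescribe $\omega_v$, by Lemma \ref{lem:dist}.

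Take $f=\otimes f_w$, compactly supported modulo the center, with $\int_{Z\bs H}f_w\chi_w^{-1}\neq0$ for all $w$ and with $f_v$ a matrix coefficient of $\rho$. The period of its Poincar\'e series is a sum over $G(F)/H(F)$. This sum is finite, as $G/H$ is affine. Shrinking the support at another place leaves only the trivial coset. So $\rho$ is a component of a cuspidal representation with non-zero period, and Lemma \ref{lem:sdglobal} applies.
\end{proof}
\end{paragr}

\section{The order of the local intertwining periods}\label{ch:order}

In this chapter $F$ is local. Our aim is Theorem \ref{thm:order}, which decides when $J^\natural_\pi$ vanishes. We write $\delta$ for a discrete series of $G$ and $\phi$ for its parameter.

\subsection{Poles and distinction}

\begin{paragr}
\begin{proposition}\label{prop:pole}
The family $J_{\delta_s}$ has at most a simple pole at $s=0$. The pole occurs if and only if $E\subset A$ and $\delta$ is distinguished.
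\end{proposition}

\begin{proof}
We first show that $J_{\delta_s}$ is holomorphic at $0$ on the sections supported away from $Y$. If $E\not\subset A$, this means all sections.

Let $F$ be non-Archimedean, with uniformizer $\varpi$ and residue field of order $q$. If there were a pole, its leading coefficient would vanish on the sections supported in the open orbit. Some orbit other than $Y$, with $W_0\neq0$, would then carry a non-zero equivariant functional. By \S\ref{S:orbits}, this functional factors through the Jacquet module of $\delta$ along $\Hom(W/W_0,W_0)$.

Let $t\in\bH$ act by $\varpi$ on $W_0$ and trivially on an $E$-stable complement. By Casselman's criterion, $t$ acts on the normalized Jacquet module with eigenvalues of absolute value $q^{-e}$, where $e>0$ unless $W_0=W$, in which case $e=0$. Frobenius reciprocity requires
$$\dim_F\Hom_E(V/W_0,W_0)=\tfrac12\dim_F\Hom(V/W_0,W_0)+e .$$
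If $E$ is a field, the left side equals the first term on the right. If $E$ is split and the two eigenspaces of $W_0$ have $D$-dimensions $a$ and $b$, it is smaller by $\frac12(a-b)^2\dim_FD$. Hence $W_0=W$ is balanced, a contradiction.

Let $F$ be Archimedean, so $m\leq2$. If $m=1$, or if $A=D$ and $E$ is split, use the convergence in Proposition \ref{prop:char}. If $m=2$ and $E=\mathbb C$, the complement of $Y$ is the open orbit.

There remains $A=\Mat_2(\RR)$ with $E$ split. Bounding the coefficients of $\delta$ by $\Xi$, we reduce to $\pi=\mathbf 1\times\mathbf 1$, $\chi=1$, and a section $f\geq0$ vanishing near $Y$. In \eqref{eq:mult} only $M$ has a pole at $s=0$. This pole is simple, with scalar residue. So the residue of $J_{\pi_s}(f)$ depends only on the restriction of $f$ to $\bP w\bH=Y$, and it vanishes. Thus the majorant stays bounded as $s\to0^+$, which proves the claim.

Every point of $Y$ lies in an $\bH$-translate of the chart used in Lemma \ref{lem:near}. By a partition of unity we are reduced to \eqref{eq:near} with $f$ compactly supported in the big cell. The proposition now follows from \eqref{eq:Tate}.
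\end{proof}
\end{paragr}

\begin{paragr}
\begin{proposition}\label{prop:sd}
If $E\subset A$ and $\delta$ is distinguished, then $\delta\simeq\delta^*$.
\end{proposition}

\begin{proof}
If $F$ is Archimedean, then $m=2$ and $\omega_\delta=\omega$, which suffices. Let $F$ be non-Archimedean and suppose that $\delta\not\simeq\delta^*$. Embed $\delta$ in $\rho_{a_1}\times\cdots\times\rho_{a_k}$, with $\rho$ unitary supercuspidal and the $a_i$ real. Then $\rho\not\simeq\rho^*$. Let $\phi_0$ be the irreducible representation of the Weil group underlying the parameter of $\rho$, so that $\phi_0\not\simeq\phi_0^\vee\otimes\omega$.

We may assume that $\phi_{0,E}$ does not contain $\chi$. If $E$ is a field this is automatic, since each summand of $\Ind_E^F\chi$ is isomorphic to its own dual twisted by $\omega$. If $E$ is split, Lemma \ref{lem:dist} allows us to change $\chi$ while keeping $\omega$.

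The family $J^\natural_{\rho_s}$ is then holomorphic at every real $s$. For $s>0$ this follows from Corollary \ref{cor:loc}. For $s=0$ it follows from Proposition \ref{prop:pole} and Corollary \ref{cor:sdcusp}. For $s<0$ it follows from \eqref{eq:FE}, because the operators $N(\rho_a,\rho^*_b)$ are holomorphic at real $a,b$ and the $\gamma$-factors involved have no real zero or pole.

By \eqref{eq:mult}, $J^\natural_{\delta_s}$ is holomorphic at $0$. Since $\gamma(0,\Lambda\phi)\neq0$, so is $J_{\delta_s}$. This contradicts Proposition \ref{prop:pole}.
\end{proof}
\end{paragr}

\subsection{The parity of the order}

\begin{paragr}
\begin{proposition}\label{prop:discrete}
The family $J^\natural_{\delta_s}$ is holomorphic for $|\Re s|<\frac12$, and non-zero there when $\Re s\neq0$. It vanishes at $s=0$ if and only if $\phi$ is symplectic and $\epsilon(\phi,\chi)\neq(-1)^r$.
\end{proposition}

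\begin{proof}
For $0<\Re s<\frac12$, the family $J_{\delta_s}$ and the factor $\gamma(2s,\Lambda\phi)$ are holomorphic and non-zero. The range $-\frac12<\Re s<0$ follows from \eqref{eq:FE} and Lemma \ref{lem:N}. After twisting $\delta$, it remains to compute the order $o$ of $J^\natural_{\delta_s}$ at $0$.

If $\delta\not\simeq\delta^*$, then $o=0$ by Propositions \ref{prop:pole} and \ref{prop:sd}. Assume $\delta\simeq\delta^*$. By Proposition \ref{prop:pole},
\begin{equation}\label{eq:range}
o\in\{0,1\}\ \text{ if $\phi$ is symplectic},\qquad o\in\{-1,0\}\ \text{ if $\phi$ is orthogonal}.
\end{equation}
An isomorphism $\delta\simeq\delta^*$ turns the contraction into a bilinear form on $\delta$. This form is symmetric or alternating; let $u=\pm1$ be its sign. Under the resulting identifications $J_{\delta^*_{-s}}=uJ_{\delta_{-s}}$, and $N$ is the identity at $s=0$ by Lemma \ref{lem:N}. Comparing leading terms in \eqref{eq:FE} gives
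\begin{equation}\label{eq:parity}
(-1)^o=u\,\kappa_A\,\epsilon(\phi,\chi).
\end{equation}
The sign $u\kappa_A$ depends on $\delta$ and $\omega$, but not otherwise on $(E,\chi)$. We claim that it equals $(-1)^r$ if $\phi$ is symplectic, and $1$ if $\phi$ is orthogonal.

\emph{Case 1: $A$ is split.} Let $t=\diag(\dots,1,-1,1)$. On the Whittaker model the bilinear form is
$$\int W(p)\,W'(tp)\,\omega(\det p)^{-1}dp,$$
the integral being over the mirabolic subgroup modulo the upper unipotent matrices \cite{Be}, \cite{Ba}. Substituting $p\mapsto tp$ gives $u=\omega(\det t)$. Since $\omega_\delta^2=\omega^m$ we have $\omega(-1)^m=1$, so $u=\kappa_A$. This proves the claim, as $r=m$ is even when $\phi$ is symplectic.

\emph{Case 2: $r$ is odd.} Take $E$ split. Then $E\not\subset A$, so $J_{\delta_s}$ has no pole. Thus $o=1$ if $\phi$ is symplectic and $o=0$ otherwise. As $\epsilon(\phi,\chi)=1$, the claim follows from \eqref{eq:parity}.

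\emph{Case 3: $r$ is even and $A$ is not split.} Then $F$ is non-Archimedean. Take $E$ split. By Case 1, \eqref{eq:range} and \eqref{eq:parity}, the transfer of $\delta$ to $\GL_m(F)$ has order $0$. By Lemma \ref{lem:dist} and Proposition \ref{prop:pole}, $\delta$ has the same order. So $u\kappa_A=1$.

We return to an arbitrary pair $(E,\chi)$. If $\phi$ is symplectic, \eqref{eq:range} and \eqref{eq:parity} give the result. If $\phi$ is orthogonal, then $\phi_E\otimes\chi^{-1}$ is conjugate-orthogonal, so $\epsilon(\phi,\chi)=1$ by \cite[\S5]{GGP}. Hence $o=0$.
\end{proof}
\end{paragr}

\begin{paragr}
\begin{theorem}\label{thm:order}
Let $\pi=(\delta_1)_{z_1}\times\cdots\times(\delta_k)_{z_k}$ with $\delta_i$ in the discrete series. Then $J^\natural_\pi$ is holomorphic in the region $|\Re z_i|<\frac12$. At a point of this region it is non-zero if and only if the parameter of $\pi$ is adapted to $(A,\chi)$.
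\end{theorem}

\begin{proof}
Apply \eqref{eq:mult} repeatedly. The operators $N$ that occur are holomorphic and invertible by Lemma \ref{lem:N}, since $|\Re(z_i+z_{i'})|<1$. The map $\Cl$ is injective. We conclude by Proposition \ref{prop:discrete}.
\end{proof}

In view of \eqref{eq:section}, this shows that $\cZ(s,\varphi,\varphi')$ is meromorphic and that the limit \eqref{eq:alpha} exists for every unitary almost tempered $\pi$.
\end{paragr}

\subsection{Proof of Theorem \ref{thm:C}}

\begin{paragr}
By Lemma \ref{lem:dist} and Proposition \ref{prop:pole}, $\Hom_H(\delta,\chi)\neq0$ exactly when $J_{\delta_s}=\gamma(2s,\Lambda\phi)^{-1}J^\natural_{\delta_s}$ has a pole at $0$. The $\gamma$-factor has a simple zero there if $\phi$ is symplectic, and does not vanish otherwise. Proposition \ref{prop:discrete} gives the theorem. \qed
\end{paragr}

\section{The Plancherel formula}\label{ch:Planch}

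This chapter proves Theorem \ref{thm:D}, by expanding the left side of \eqref{eq:Tate} spectrally and computing the limit.

\subsection{Reduction to a singular integral}

\begin{paragr}
By a partition of unity we may assume that $T_\pi$ is supported near a point $\delta_1\times\cdots\times\delta_p$. Let $\phi_a$ be the parameter of $\delta_a$ and $m_a=\dim\phi_a$. For small $x\in\RR^p$ let $\pi_x=(\delta_1)_{ix_1}\times\cdots\times(\delta_p)_{ix_p}$, with parameter $\phi_x$. By \cite{Sh1} and \cite{HII} (see also \cite{BP}), the Plancherel measure near a point in general position is
\begin{equation}\label{eq:muG}
d\mu_G=\frac{|\gamma^*(0,\phi_x\otimes\phi_x^\vee)|}{\gamma^*(0,\mathbf 1)}\,d'x,\qquad d'x=2\pi\,\boldsymbol\delta\Big(\sum_am_ax_a\Big)\prod_a\frac{dx_a}{2\pi}.
\end{equation}
Here $\boldsymbol\delta$ is the Dirac measure. Near other points the density is divided by the degree of $x\mapsto\pi_x$.

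By \eqref{eq:Tate} and Fubini's theorem, which applies by Corollary \ref{cor:loc},
\begin{equation}\label{eq:limit}
\int_{Z\bs H}f\chi^{-1}=\lim_{s\to0^+}2ns\,\gamma^*(0,\mathbf 1)\int\frac{\mathcal F(s,x)}{\gamma(2s,\Lambda\phi_x)}\,d\mu_G(\pi_x),
\end{equation}
where
$$\mathcal F(s,x)=\gamma(2s,\Lambda\phi_x)\sum_\varphi\cZ(s,T_{\pi_x}\varphi,\varphi).$$
By Theorem \ref{thm:order}, $\mathcal F$ is smooth in $(s,x)$ near $s=0$.
\end{paragr}

\begin{paragr}
Put $z_a=s+ix_a$. Up to a smooth factor, the integrand of \eqref{eq:limit} with respect to $d'x$ is
$$\varrho(z)=\prod_{\substack{a<b\\ \phi_a\simeq\phi_b}}(z_a-z_b)^2\prod_{\substack{a<b\\ \phi_b\simeq\phi_a^\vee\omega}}\frac1{z_a+z_b}\prod_{\phi_a\text{ symplectic}}\frac1{2z_a}.$$

\begin{lemma}\label{lem:fractions}
The function $\varrho$ is a sum of fractions with polynomial numerators, in which each denominator is a product of some of the linear forms $z_a+z_b$ and $2z_a$ above, involving pairwise disjoint sets of variables.
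\end{lemma}

\begin{proof}
Group the indices according to the set $\{\phi_a,\phi_a^\vee\omega\}$. Then $\varrho$ is a product over the groups. Let $\Delta$ denote the Vandermonde determinant.

If the two parameters of a group are distinct, call the two sets of variables $z'$ and $z''$. The factor is $\Delta(z')^2\Delta(z'')^2/\prod(z'_a+z''_b)$. We expand $\Delta(z')\Delta(z'')/\prod(z'_a+z''_b)$ as Cauchy's determinant, bordered by monomials if the two sets have different sizes.

For an orthogonal group the factor is $\Delta(z)^2/\prod_{a<b}(z_a+z_b)$. We use Schur's identity
$$\prod_{a<b}\frac{z_a-z_b}{z_a+z_b}=\mathrm{Pf}\Big(\frac{z_a-z_b}{z_a+z_b}\Big),$$
with the matrix bordered by ones if its size is odd.

For a symplectic group we must divide further by $\prod 2z_a$. In each term of the Pfaffian, the remaining factor $\Delta(z)$ is divisible by $z_a-z_b$ for every matched pair. We then use
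$$\frac{(z_a-z_b)^2}{z_az_b(z_a+z_b)}=\frac1{z_a}+\frac1{z_b}-\frac4{z_a+z_b}.\qedhere$$
\end{proof}
\end{paragr}

\subsection{Proof of Theorem \ref{thm:D}}

\begin{paragr}
Consider one fraction from Lemma \ref{lem:fractions}. Write its denominator as $\prod_{b=1}^q(2s+iu_b)$, where each $u_b$ is of the form $x_a+x_{a'}$ or $2x_a$.

Suppose first that some variable does not occur in the denominator. Then the $u_b$ are independent on the hyperplane $\sum m_ax_a=0$. Each factor $(2s+iu_b)^{-1}$ converges as a distribution when $s\to0^+$. So the integral stays bounded and contributes nothing to \eqref{eq:limit}.

Suppose next that all variables occur. Then $\sum m_ax_a=\sum w_bu_b$, with $w_b>0$ and $\sum w_b=n$. For a test function $U$ on $\RR^q$ we have
\begin{equation}\label{eq:model}
\lim_{s\to0^+}2ns\int U(u)\,2\pi\boldsymbol\delta\Big(\sum w_bu_b\Big)\prod_b\frac{du_b}{2\pi(2s+iu_b)}=U(0).
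\end{equation}
Indeed, write $(2s+iu_b)^{-1}=\int_0^\infty e^{-t_b(2s+iu_b)}dt_b$. The integral becomes $\int_{\RR_+^q}e^{-2s\sum t_b}\widehat U(t)\,dt$. The function $\widehat U$ is invariant under translation by $\RR w$. It is a Schwartz function modulo this line, with integral $U(0)$. Integration along the line produces the factor $1/(2ns)$.

The set $u=0$ parametrizes an open part of $\mathcal T$. So the limit in \eqref{eq:limit} is the integral of $\mathcal F(0,\cdot)$ against a measure on $\mathcal T$ which has a smooth density in the coordinates $y$. We can compute this density at a point in general position.

At such a point, in the notation of \S\ref{S:Planch}, there is a single fraction, and $q=k+l$. The quotient $\gamma(2s,\Lambda\phi_x)/\prod(2s+iu_b)$ equals $\gamma^*(0,\Lambda\phi)$ at $s=0$, $u=0$. The change of variables from $x$ to $(u,y)$ has Jacobian $2^{-k}$. By \eqref{eq:muG} and \eqref{eq:model} the measure is
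$$2^{-k}\,\frac{|\gamma^*(0,\phi\otimes\phi^\vee)|}{\gamma^*(0,\Lambda\phi)}\prod_b\frac{dy_b}{2\pi}.$$
Now $\phi\otimes\phi^\vee=\Lambda\phi\oplus\Sigma\phi$. Moreover $\gamma(s,\Lambda\phi)$ is real and non-zero for $0<s<1$, so $\gamma^*(0,\Lambda\phi)$ has sign $\varepsilon(\pi)$. The measure is therefore $\varepsilon(\pi)\,d\mu_{\mathcal T}$, which proves the formula.

The left side of the formula does not involve $\Phi$. It is $(H,\chi)$-equivariant on both sides, and it is non-negative on $f*\tilde f$. Letting the support of $T_\pi$ shrink to a point and using the continuity of $\alpha_\pi$, we obtain the last assertions of the theorem. \qed
\end{paragr}

\section{Proofs of the global theorems}\label{ch:end}

We return to the setting of \S\ref{S:setting}, and combine the Maass--Selberg relation with Theorem \ref{thm:order}.

\subsection{Proof of Theorem \ref{thm:A}}

\begin{paragr}
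The functions $L^S(s,\Lambda\Pi)$ and $L^S(s,\Sigma\Pi)$ do not vanish at $s=1$ \cite{Sh2}. Their product has a pole there if and only if $\pi=\pi^*$, and this pole is simple \cite{JS}. If $\pi\neq\pi^*$, condition 1 therefore fails, and $\cP=0$ by Lemma \ref{lem:sdglobal}.

Assume $\pi=\pi^*$. By \eqref{eq:M} and Lemma \ref{lem:N} we have $M(0)=-1$. Proposition \ref{prop:MS} gives
$$\cR(f)=-n\,\Res_{s=0}J(f,s).$$
The local factors in \eqref{eq:Euler} are holomorphic at $0$ by Theorem \ref{thm:order}. Hence $\cR=0$ if condition 1 fails. If condition 1 holds, we get
\begin{equation}\label{eq:main}
\cR(f)=\frac n2\,\frac{\Delta_G^S}{\Delta_{\bH}^S}\,\frac{L^S(\frac12,\Pi_E\otimes\chi^{-1})\,L^{S,*}(1,\Lambda\Pi)}{L^S(1,\Sigma\Pi)}\prod_{v\in S}J^\natural_{\pi_v}(f_v).
\end{equation}
By \eqref{eq:R}, $\cR\neq0$ if and only if $\cP\neq0$. The local factors of $L(s,\Pi_E\otimes\chi^{-1})$ are finite at $\frac12$, since each $\pi_v$ is almost tempered. The theorem follows from \eqref{eq:main} and Theorem \ref{thm:order}. \qed
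\end{paragr}

\subsection{Proof of Theorem \ref{thm:B}}

\begin{paragr}
Take $S$ so large that all data are unramified outside $S$, and that $g_0$ and $j'$ lie in the maximal compact subgroups there. Let $f$ be spherical outside $S$, and given by \eqref{eq:section} with $\varphi'=\varphi$ at the places of $S$. We apply \eqref{eq:main} to $R(g_0)f$.

By Lemma \ref{lem:near} and the product formula,
$$\prod_{v\in S}J^\natural_{\pi_v}(R(g_0)f_v)=(\varphi,\varphi)_{\rm Pet}\prod_{v\in S}\frac{\alpha_{\pi_v}(\varphi_v,\varphi_v)}{(\varphi_v,\varphi_v)} .$$

In \eqref{eq:R} we integrate over the matrices $\bar n(y)$, $y\in B_v$, at the places of $S$. Outside $S$ the integral points of $\mathbf Q\bs\GL_2(B)$ have volume $(\Delta_H^S)^2/\Delta_{\bH}^S$. Since $\Phi_v(0)=1$ and $\int\Phi'_v=1$, we get
$$\cR(R(g_0)f)=\frac{(\Delta_H^S)^2}{\Delta_{\bH}^S}\,\cP(\varphi)\,\cP\big(R(j')(\bar\varphi\cdot\omega\circ\nu)\big).$$
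The element $j'\in G(F)$ normalizes $H$ and takes $\chi$ to its Galois conjugate $\chi^c$. On $H(\A)$ we have $\omega\circ\nu=\chi\chi^c$. So the last factor equals $\overline{\cP(\varphi)}$, and the theorem follows. \qed
\end{paragr}

\subsection{Proof of Corollary \ref{cor:GJ}}

\begin{paragr}
By condition 1 and \cite{Ar2}, every $\phi_v$ is symplectic. Its irreducible summands which are not symplectic therefore occur in dual pairs, and each pair has sign $1$. It follows that $\epsilon(\phi_v,1)=1$ in case (i), and $\epsilon(\phi_v,1)=(-1)^n=-1$ in case (ii).

Theorem \ref{thm:A} requires (i) at the places where $D$ is split and (ii) at the others. This gives the necessity of the condition and the uniqueness of $D$.

Conversely assume that (i) or (ii) holds at every place. The global root number is $1$ by condition 2. So (ii) holds at a finite and even number of places, none of which splits in $E$. Let $D$ be ramified exactly there. Then $D\supset E$, and $\Pi$ is the transfer of a cuspidal representation of $\GL_n(D)$ by \cite{BR}. Theorem \ref{thm:A} gives a non-zero period. This proves 1.
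\end{paragr}

\begin{paragr}
For 2, let $K/F$ be cyclic of degree $n$. Let $v$ be a finite place which is inert in $E$ and splits into places $v_1,\dots,v_n$ of $K$. Choose a quaternion algebra over $K$ containing $EK$, ramified at $v_1$ and split at $v_2,\dots,v_n$.

The Poincar\'e series used for Corollary \ref{cor:sdcusp} gives an automorphic representation of its unit group with non-zero toric period, with the following local components. It is trivial at $v_1$, unramified at $v_2,\dots,v_n$, and supercuspidal at one further place where the algebra and $EK$ are split. Let $\sigma$ be its transfer to $\mathrm{PGL}_2$ over $K$. By the case $n=1$ of Theorem \ref{thm:A}, we have $L(\frac12,\sigma_{EK})\neq0$, and the Steinberg component $\sigma_{v_1}$ has sign $-1$.

The Galois conjugates $\sigma^g$ are pairwise distinct. So the automorphic induction $\Pi$ of $\sigma$ to $\GL_{2n}(\A)$ is cuspidal \cite{AC}. We have $L(s,\Pi_E)=L(s,\sigma_{EK})$ and
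$$L^S(s,\Pi,\wedge^2)=\zeta_K^S(s)\prod_{\{g,g^{-1}\},\ g\neq1}L^S(s,\sigma\times\sigma^g).$$
Thus conditions 1 and 2 hold.

The parameter $\phi_v$ has summands of dimension $1$, so $\Pi$ can only come from an algebra $A$ which is split at $v$. It also has a symplectic summand of sign $-1$, so it is not adapted to such an algebra. By Theorem \ref{thm:A}, all the periods vanish. \qed
\end{paragr}

\end{document}
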